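\documentclass[a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[T1]{fontenc}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\renewcommand{\d}{\mathbf d}
\newcommand{\1}{\mathbf 1}
\newcommand{\D}{\mathcal D}
\newcommand{\K}{\mathcal K}
\newcommand{\calC}{\mathcal C}
\newcommand{\tF}{\widetilde F}
\newcommand{\tr}{\operatorname{tr}}
\renewcommand{\Re}{\operatorname{Re}}

\title[A massless photon at every coupling]{A massless photon at every coupling in 4D lattice gauge theory with many flavours}
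\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study compact $U(n)$ lattice gauge theory on $\Z^4$, and in particular lattice QED ($n=1$), coupled to $N$ flavours of dynamical staggered fermions. Without matter, these theories are massive at strong coupling. We prove that finitely many fermions remove the massive phase altogether: if $N\geq N_0(n)$ and the masses lie in $(0,1]$, there is no mass gap at any inverse coupling $\beta\geq0$, and the photon propagator is bounded below by a multiple of $1/k^2$ at small momentum. More generally, with masses $m_1,\dots,m_N>0$, the theory has a gap when
\[
\lambda=\beta+\sum_{j=1}^N(1+m_j)^{-4}
\]
is small, and a massless photon when $\lambda$ is large. Both thresholds depend only on $n$.

At $\beta=0$ the action has no Maxwell term and the gauge field can be integrated out. We thus obtain a purely fermionic nearest-neighbour model in which a massless photon is generated dynamically. The proof is non-perturbative. It combines a strict form of Lieb's flux phase theorem, the removal of magnetic monopoles and a Cram\'er--Rao inequality.
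\end{abstract}

\maketitle

\section{Introduction}

\subsection{Context.}
Compact $U(1)$ gauge theory on $\Z^4$ is the lattice version of electromagnetism. Its long-distance behaviour is decided by its topological defects, the magnetic monopoles. Garban and Sep\'ulveda \cite{GS} quantified their effect in the pure gauge theory, and asked what can be said once matter is present. In this paper the matter consists of dynamical fermions. We allow the gauge group to be $U(n)$ for any fixed $n\geq1$. The reader will lose little by keeping to $n=1$.

Let $L\geq4$ be a power of $2$ and let $\T_L=(\Z/L\Z)^4$. A gauge field assigns matrices $U(x,y)=U(y,x)^{-1}\in U(n)$ to the oriented edges, and $U_p$ denotes its holonomy around a plaquette $p$. We call signs $\eta_{xy}=\eta_{yx}=\pm1$ on the edges \emph{admissible} if their product is $-1$ around every plaquette and along every straight line winding once around the torus.

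\begin{definition}[Lattice gauge theory with staggered fermions]\label{d.model}
Fix admissible signs. Let $H(U)$ be the Hermitian operator on $\ell^2(\T_L;\mathbb C^n)$ whose non-zero blocks are $H(x,y)=\frac12\eta_{xy}U(x,y)$ for neighbours $x,y$, and set
\[
\D_m(U):=\det\big(m+iH(U)\big)\geq0 .
\]
Given $\beta\geq0$ and masses $m_1,\dots,m_N\geq0$, define
\begin{equation}\label{e.model}
\P_L(dU):=\frac1{Z_L}\prod_p e^{\beta\Re\tr U_p}\prod_{j=1}^N\D_{m_j}(U)\,dU,
\end{equation}
where $dU$ is the product of normalized Haar measures. A \emph{state} is a weak limit point $\P$ of $\P_L$ as $L\to\infty$.
\end{definition}

Conjugation by $i^{x_1+\dots+x_4}$ turns $iH$ into the usual staggered Dirac operator with antiperiodic boundary conditions. The measure \eqref{e.model} is therefore the law of the gauge field after the fermions have been integrated out.

Every state is reflection positive, and so has a transfer matrix $0\leq\mathsf T\leq1$ (Section \ref{ss.RP}). We say that it has a \emph{mass gap} if $\mathsf T$ has no spectrum in $(1-\varepsilon,1)$ for some $\varepsilon>0$. The eigenvalue $1$ may be degenerate, so coexistence of massive phases does not count as masslessness. Without fermions, the picture is classical.

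\begin{theorem}[Massive versus massless phase \cite{OS,Guth,FS}]
Let $n=1$ and $N=0$. For small $\beta$ there is a mass gap and Wilson loops obey the area law. For large $\beta$, with the Villain action, Wilson loops obey the perimeter law and there is no mass gap.
\end{theorem}

Dynamical charges can screen Wilson loops, so in their presence it is the photon that identifies the Coulomb phase. An old idea, going back to Bjorken \cite{Bj} and Zel'dovich \cite{Ze}, is that fermions can do more than coexist with the photon: they can \emph{create} it, even if the action has no Maxwell term. On the lattice, this would mean that with enough flavours the Coulomb phase reaches all the way to infinite coupling, $\beta=0$.

\subsection{Main result.}
We prove that this is the case. Throughout, $c$ and $C$ denote positive constants that depend only on $n$, and
\begin{equation}\label{e.lambda}
\lambda:=\beta+\sum_{j=1}^N(1+m_j)^{-4}.
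\end{equation}

\begin{theorem}\label{t.main}
There exist $0<\lambda_-<\lambda_+<\infty$, depending only on $n$, such that the following holds for all $\beta\geq0$, $N\geq0$ and $m_1,\dots,m_N>0$.
\begin{enumerate}[(i)]
\item If $\lambda\leq\lambda_-$, the state is unique and has a mass gap.
\item If $\lambda\geq\lambda_+$, no state has a mass gap.
\end{enumerate}
In particular, if $N\geq16\lambda_+$ and all masses lie in $(0,1]$, there is no mass gap for any $\beta\geq0$.
\end{theorem}

Part (i) is a routine high-temperature statement. We include it to show that the condition in (ii) is optimal up to a constant factor. For instance, at $\beta=0$ with many flavours of mass $m$, the gap closes when $m$ is of order $N^{1/4}$. Note also that $\lambda_+$ stays fixed as the masses tend to $0$.

The next theorem identifies the massless excitation as a photon. Let $\theta$ be the $\R/2\pi\Z$-valued $1$-form defined by $e^{i\theta(e)}=\det U(e)$, and let $[\d\theta(p)]\in[-\pi,\pi)$ be the plaquette angle. We write $B_{\mu\nu}(x)$ for the value of a $2$-form $B$ on the plaquette with lowest corner $x$ and directions $\mu,\nu$. Further notation is in Section \ref{ss.forms}.

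\begin{theorem}\label{t.photon}
Let $\lambda\geq\lambda_+$ and $m_1,\dots,m_N>0$, and put
\[
\kappa:=\beta+C+C\sum_j(m_j^{-2}+m_j^{-4}).
\]
In every state there is a centred, stationary, real $2$-form $B$, which is a function of $\d\theta$ and has the following properties.
\begin{enumerate}[(a)]
\item \emph{(Bianchi identity.)} $\d B=0$ almost surely.
\item \emph{(Locality.)} $\|B(p)-[\d\theta(p)]\|_{L^2}\leq Ce^{-c\lambda}$. For each $r\geq1$ there is a bounded function $B^{(r)}(p)$ of the plaquette angles within $\ell^\infty$-distance $r$ of $p$ such that $\|B(p)-B^{(r)}(p)\|_{L^2}\leq Ce^{-c\lambda r}$.
\item \emph{(Photon pole.)} For every finitely supported $2$-form $h$, with $J=\d^*h$,
\begin{equation}\label{e.pole}
\E\big[\langle B,h\rangle^2\big]\geq\frac1\kappa\langle J,(-\Delta)^{-1}J\rangle-C\|J\|^2 .
\end{equation}
\item \emph{(Slow decay.)} For all large $R$,
\begin{equation}\label{e.slow}
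\sum_{|x|_\infty\leq R}|x|^2\,\big|\E[B_{12}(0)B_{12}(x)]\big|\geq\frac c\kappa R^2 .
\end{equation}
\end{enumerate}
\end{theorem}

By (a) we may write $B=\d A$, and then $\langle B,h\rangle=\langle A,J\rangle$. So \eqref{e.pole} says that the transverse propagator of $A$ is at least $1/(\kappa k^2)-C$. In other words, the renormalized charge squared is at least $1/\kappa$, which at $\beta=0$ and fixed mass is of order $1/N$. The growth in \eqref{e.slow} is that of the free Maxwell field, whose correlations decay like $|x|^{-4}$.

At $\beta=0$ the gauge field can be integrated out edge by edge. For $n=1$ and equal masses, what remains is the Grassmann weight
\begin{equation}\label{e.fermi}
\prod_xe^{-m\,\bar\psi_x\cdot\psi_x}\prod_{\{x,y\}}\ \sum_{k=0}^N\frac1{k!^2}\Big(-\tfrac14(\bar\psi_x\cdot\psi_y)(\bar\psi_y\cdot\psi_x)\Big)^k,
\end{equation}
where $\psi_x,\bar\psi_x$ have $N$ components and the second product runs over edges. For $N=1$ this is the monomer--dimer model, which has no phase transition for $m>0$ \cite{HL}.

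\begin{corollary}\label{c.fermi}
Let $N\geq16\lambda_+$ and $0<m\leq1$. In any subsequential infinite-volume limit of the purely fermionic model \eqref{e.fermi}, and for every $\mu>0$, there are two local polynomials in $\psi,\bar\psi$ whose truncated correlation at separation $x$ is not $O(e^{-\mu|x|})$.
\end{corollary}

Massless flavours are treated in Corollary \ref{c.chiral}.

\subsection{Links with previous works.}
\begin{enumerate}
\item The proofs of the Coulomb phase in \cite{Guth,FS}, and the estimates of \cite{GS}, are based on duality and on the Gaussian structure of the Villain action. The fermion determinant is non-local and its Fourier coefficients have both signs, so these tools do not apply to \eqref{e.model}. We do borrow from \cite{GS} the idea of treating the integer part of the plaquette angle as an additional random variable.

\item For non-compact gauge fields, which have no monopoles, Brydges and Seiler \cite{BS} proved absence of exponential clustering in several models with matter. Dimock and Hurd \cite{DH} showed by a renormalization group analysis that QED with heavy fermions flows to the free photon field. In these works the Maxwell term is part of the action.

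\item Rigorous results on gauge fields with fermions at strong coupling include the cluster expansion of Osterwalder and Seiler \cite{OS}, and the proof by Salmhofer and Seiler \cite{SS} of chiral symmetry breaking at $\beta=0$ for one massless flavour. That many \emph{heavy} flavours induce a plaquette action is a classical observation \cite{Ha,HH}, based on an expansion in $1/m$ which diverges for light fermions. For many light flavours, de Forcrand, Kim and Unger \cite{FKU} found numerically, for $SU(3)$, that the usual strong-coupling picture fails. Induced gauge fields also underlie the large-$N$ theory of antiferromagnets \cite{AM}. We know of no earlier proof of a massless photon at $\beta=0$.

\item Lieb \cite{Lieb} used reflection positivity to show that flux $\pi$ is optimal for fermions at half filling; see also \cite{MN}. Goller and Porta \cite{GP} combined this with chessboard estimates to bound the cost of defects in a two-dimensional $\Z_2$ gauge theory. Proposition \ref{p.flux} is a bound of the same kind, for continuous flux and with the right dependence on the mass.

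\item That a closed field strength with a non-zero response must be massless is, in physics, the Goldstone theorem for higher-form symmetries \cite{GKSW,DHM}. That dilute defects should not spoil this was argued in \cite{FNN,HW}. Our monopole current is a randomized version of that of \cite{DT}. We also use the observation of Vafa and Witten \cite{VW} that massive propagators can be bounded uniformly in the gauge field.
\end{enumerate}

\subsection{Idea of proof.}
\begin{enumerate}
\item \emph{Fermions suppress flux.} A flavour of mass $m$ makes each plaquette with a large angle cost at least $c(1+m)^{-4}$. We prove this by reflecting an optimal configuration until it is two-dimensional. The two remaining momenta then act as a variable mass, and analyticity in that mass makes Lieb's inequality strict. A subharmonicity argument gives a matching lower bound on $Z_L$ whose loss is only polynomial in $\lambda$ per site, even for massless fermions.

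\item \emph{Monopoles can be removed.} In four dimensions monopoles form closed loops, and by (1) these are small. We span each loop by a surface and subtract it from the plaquette angles. The result is an exactly closed field that depends almost locally on $U$.

\item \emph{The closed field fluctuates.} Shifting $\theta$ by a real $1$-form $f$ shifts this field by exactly $\d f$. By gauge invariance, the Fisher information of the shift is of order $\|\d f\|^2$. The Cram\'er--Rao inequality then gives \eqref{e.pole}, which is incompatible with $\d B=0$ if correlations are summable.
\end{enumerate}

\subsection{Organization of the paper.}
Section \ref{s.prelim} contains preliminaries. Sections \ref{s.flux}, \ref{s.monopoles} and \ref{s.pole} carry out the three steps above, and allow the masses to vanish. Section \ref{s.proof} proves the two theorems and Section \ref{s.coro} the corollaries.

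\section{Preliminaries}\label{s.prelim}

\subsection{Discrete differential forms.}\label{ss.forms}
Forms are real antisymmetric functions on oriented cells, with the $\ell^2$ inner product over positively oriented cells. We write $\d$ for the exterior derivative, $\d^*$ for its adjoint and $-\Delta=\d\d^*+\d^*\d$. Distances between cells are distances between their centres.

On $\Z^4$ we take Fourier transforms with each cell placed at its centre. Then $\d$ acts as $i\hat k\wedge$, where $\hat k_\mu=2\sin(k_\mu/2)$ and $k\in[-\pi,\pi]^4$. Let $\varpi(k)$ be the orthogonal projection onto the range of $\hat k\wedge$. For a $1$-form $f$ and a $2$-form $h$ of finite support, with integrals taken against $dk/(2\pi)^4$,
\begin{gather}
\|\d f\|^2=\int|\hat k|^2|(1-\varpi)\hat f|^2,\qquad \|\d^*h\|^2=\int|\hat k|^2|\varpi\hat h|^2,\label{e.fourier}\\
\langle\d^*h,(-\Delta)^{-1}\d^*h\rangle=\int|\varpi\hat h|^2=\sup_f\frac{\langle\d f,h\rangle^2}{\|\d f\|^2}.\label{e.sup}
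\end{gather}

\begin{lemma}\label{l.kernel}
Let $\K$ be a real symmetric kernel on the edges, or on the plaquettes, of $\Z^4$, invariant under translations and under $x\mapsto-x$. Suppose that $\sum_{\sigma'}|\sigma-\sigma'|^2|\K(\sigma,\sigma')|\leq\mathsf m<\infty$ for every cell $\sigma$.
\begin{enumerate}[(a)]
\item For edges: if $\K\d=0$, then $|\langle f,\K f\rangle|\leq C\mathsf m\|\d f\|^2$.
\item For plaquettes: if $\d\K=0$, then $|\langle h,\K h\rangle|\leq C\mathsf m\|\d^*h\|^2$.
\end{enumerate}
\end{lemma}

\begin{proof}
By the symmetries, the symbol $\widehat\K(k)$ is a real symmetric matrix whose entries are cosine series. Hence $\|\widehat\K(k)-\widehat\K(0)\|\leq C\mathsf m|\hat k|^2$.

In case (a), $\widehat\K(k)\hat k=0$. Letting $k\to0$ along each axis gives $\widehat\K(0)=0$. In case (b), the same limit gives $e_\mu\wedge\widehat\K(0)\omega=0$ for all $\mu$ and $\omega$, and again $\widehat\K(0)=0$. The hypotheses also say that $\widehat\K=(1-\varpi)\widehat\K(1-\varpi)$ in case (a) and $\widehat\K=\varpi\widehat\K\varpi$ in case (b). Now use \eqref{e.fourier}.
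\end{proof}

\subsection{The staggered operator.}
Put $V=L^4$ and write $\1$ for the trivial gauge field. Two admissible choices of signs differ by a $\pm1$-valued gauge transformation. So $\D_m$ does not depend on the choice, and $\D_m$ and $\P_L$ are invariant under gauge transformations and under all symmetries of the lattice.

We have $\|H\|\leq4$. Splitting the sites into even and odd ones gives
\begin{equation}\label{e.bip}
H=\begin{pmatrix}0&K\\K^*&0\end{pmatrix},\qquad \D_m=\det(m^2+KK^*)=\det(m^2+H^2)^{1/2}.
\end{equation}
The eigenvalues of $H(\1)^2$ are $\sum_\mu\cos^2k_\mu$ with $k_\mu\in\frac{2\pi}L(\Z+\frac12)$, as in Step 2 of Proposition \ref{p.flux} below. They are non-zero. Hence $\D_0(\1)>0$, and by analyticity $\D_0>0$ almost everywhere. In particular $\P_L$ is well defined for, and continuous in, $m_j\geq0$.

The propagator $G=(m+iH)^{-1}$ satisfies $\|G\|\leq1/m$ and $G(y,x)=\pm G(x,y)^*$. We write $|\cdot|$ for the Hilbert--Schmidt norm of an $n\times n$ block.

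\begin{lemma}\label{l.hop}
For $m\geq20$ we have $\log\D_m(U)=\mathrm{const}+\sum_\gamma a_\gamma\Re\tr U_\gamma$. The sum runs over closed walks of length $|\gamma|\geq4$, $U_\gamma$ is the holonomy, and $\sum_{\gamma\ni e}|a_\gamma|e^{|\gamma|}\leq Cm^{-4}$ for each edge $e$.
\end{lemma}

\begin{proof}
Expand $\tr\log(1+iH/m)$. Closed walks have even length, and those of length $2$ contribute a constant. A rooted walk of length $k$ has $|a_\gamma|=k^{-1}(2m)^{-k}$, and at most $2k\,8^{k-1}$ such walks use $e$.
\end{proof}

\subsection{Reflection positivity.}\label{ss.RP}
Let $\vartheta$ be a reflection of the torus in a pair of opposite hyperplanes that bisect edges. It exchanges two halves $\T^\pm$, and acts on gauge fields by $\vartheta U(x,y)=U(\vartheta x,\vartheta y)$. Let $U^\pm$ be the $\vartheta$-invariant field that equals $U$ on $\T^\pm$ and is the identity on the edges crossing the hyperplanes. The next lemma is a determinantal form of the arguments of \cite{OS,Lieb}.

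\begin{lemma}\label{l.RP}
\begin{enumerate}[(a)]
\item For all $U$ and $m\geq0$, we have $\D_m(U)^2\leq\D_m(U^+)\D_m(U^-)$. The same holds on the two-dimensional torus.
\item If $O$ is a bounded gauge-invariant function of the edges of $\T^+$, then $\E_L[\overline{O(\vartheta U)}O(U)]\geq0$.
\end{enumerate}
\end{lemma}

\begin{proof}
By continuity we may take all masses positive. Keep the signs in $\T^+$, put $\eta_{\vartheta e}=-\eta_e$ for $e$ in $\T^+$, and put $\eta=1$ on the crossing edges. These signs are admissible, since $L/2$ is even. By a gauge transformation supported in $\T^-$, we may assume that $U$ is the identity on the crossing edges.

Let $A(U)$ be the restriction of $m+iH(U)$ to $\T^+$, and let $P$ be the projection onto the two boundary layers of $\T^+$. Identifying $\T^-$ with $\T^+$ through $\vartheta$, we have
\[
m+iH(U)=\begin{pmatrix}A(U)&\frac i2P\\ \frac i2P&A(\vartheta U)^*\end{pmatrix}.
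\]
Set $X=\frac12PA^{-1}P$. The Schur complement and Cauchy--Binet formulas give
\begin{align*}
\D_m(U)&=\det A(U)\,\overline{\det A(\vartheta U)}\,\det\big(1+X(\vartheta U)^*X(U)\big)\\
&=\sum_{|I|=|I'|}a_{II'}(U)\,\overline{a_{II'}(\vartheta U)},
\end{align*}
where $a_{II'}$ is $\det A$ times the minor of $X$ with rows $I$ and columns $I'$. Part (a) now follows from Cauchy--Schwarz. The gauge transformation made above does not change $\D_m(U^-)$.

For (b), the formula shows that each determinant is a positive definite kernel in the restrictions of $U$ and $\vartheta U$ to $\T^+$. So is the weight $\exp(\beta\Re\tr[U(e)\vartheta U(e)^{-1}])$ of each crossing plaquette. Products of positive definite kernels are positive definite.
\end{proof}

Property (b) passes to any state $\P$, for the half-space $\{x_1\geq1\}$. The form $\E[\overline{O(\vartheta U)}O'(U)]$, on bounded local gauge-invariant functions in this half-space, defines the Osterwalder--Schrader Hilbert space $\mathcal H$. Its norm is dominated by the $L^2(\P)$ norm. Translation by $2e_1$ induces the transfer matrix $\mathsf T$, a non-negative self-adjoint contraction on $\mathcal H$ \cite{OS}.

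Call a plaquette \emph{bad} if $|[\d\theta(p)]|\geq\pi/3$. In that case $U_p$ has an eigenvalue $e^{i\phi}$ with
\begin{equation}\label{e.badangle}
\pi/(3n)\leq|\phi|\leq\pi .
\end{equation}
Let $\calC$ be the set of plaquettes in directions $1,2$ whose lowest corner has $x_1$ and $x_2$ even. Their vertex sets tile the torus by $2\times2\times1\times1$ \emph{blocks}, and the hyperplanes between blocks bisect edges. By Lemma \ref{l.RP}(b), the chessboard estimate \cite{FILS} applies to these blocks. It states that for every $S\subset\calC$,
\begin{equation}\label{e.chess}
\P_L(\text{all of $S$ is bad})\leq\P_L(\text{all of $\calC$ is bad})^{|S|/|\calC|}.
\end{equation}
The $24$ images of $\calC$ under lattice symmetries partition the set of plaquettes.

\section{Free energy of a flux pattern}\label{s.flux}

The goal of this section is the following Peierls estimate.

\begin{proposition}\label{p.peierls}
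If $\lambda_+$ is large enough and $\lambda\geq\lambda_+$, then for all large $L$ and every set $S$ of plaquettes,
\[
\P_L(\text{all of $S$ is bad})\leq e^{-c\lambda|S|}.
\]
\end{proposition}

\subsection{A strict flux phase inequality.}

\begin{proposition}\label{p.flux}
Let $m\geq0$ and $L\geq L_0(m,n)$. If every plaquette of $\calC$ is bad for $U$, then
\[
\D_m(U)\leq\D_m(\1)\exp\big(-c(1+m)^{-4}V\big).
\]
\end{proposition}

\begin{proof}
\emph{Step 1: reduction to a periodic abelian field.}
The fields for which all of $\calC$ is bad form a compact set, which is stable under $U\mapsto U^\pm$ for reflections between blocks. Let $U$ maximize $\D_m$ on this set. By Lemma \ref{l.RP}(a), $U^+$ and $U^-$ are maximizers too.

Start with a box consisting of one block. Reflect in a face of the box, keeping the half that contains it, and replace the box by its union with its mirror image. Repeat until the box is the whole torus. We obtain a maximizer that is generated by reflections from its values on one block, and is the identity on all edges between blocks.

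A gauge transformation on that block, extended by reflections, makes the field diagonal. Its determinant is therefore $\prod_{a=1}^n\D_m(u_{\phi_a})$. Here $u_\phi$ is the $U(1)$ field generated in this way by a plaquette of flux $\phi$, and at least one $\phi_a$ satisfies \eqref{e.badangle}. It thus suffices to show, for $U(1)$ fields, that
\begin{equation}\label{e.Psi}
\Psi_L(m,\phi):=V^{-1}\log\frac{\D_m(u_0)}{\D_m(u_\phi)}
\end{equation}
is non-negative for all $\phi$, and is at least $c(1+m)^{-4}$ under \eqref{e.badangle}.

\emph{Step 2: reduction to two dimensions.}
The field $u_\phi$ does not depend on $x_3,x_4$ and is trivial on edges in these two directions. For a suitable admissible choice of signs,
\[
H=H^{(2)}\otimes1\otimes1+\epsilon\otimes H^{(1)}\otimes1+\epsilon\otimes\epsilon\otimes H^{(1)}.
\]
Here $H^{(2)}$ is the two-dimensional operator in the field $u_\phi$, each $\epsilon$ is the parity of the site in the corresponding factor, and $H^{(1)}$ is the antiperiodic hopping operator on a cycle. The eigenvalues of $H^{(1)}$ are $\cos k$ with $k\in\frac{2\pi}L(\Z+\frac12)$. The three terms anticommute, so $H^2$ is the sum of their squares. By \eqref{e.bip},
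\begin{equation}\label{e.reduce}
\Psi_L(m,\phi)=L^{-2}\sum_{k_3,k_4}\psi_L(M,\phi),\qquad M^2=m^2+\cos^2k_3+\cos^2k_4,
\end{equation}
where $\psi_L$ is the two-dimensional analogue of \eqref{e.Psi}.

In two dimensions, run Step 1 on a maximizer among all $U(1)$ fields, starting from a single vertex. This shows that the trivial field is a maximizer, which is Lieb's theorem. Hence $\psi_L\geq0$, and so $\Psi_L\geq0$.

\emph{Step 3: strictness in two dimensions.}
Let $\nu_{L,\phi}$ be the normalized eigenvalue distribution of $H^{(2)}$. It is supported in $[-2,2]$. Its $k$th moment is a trigonometric polynomial in $\phi$, independent of $L$ once $L>k$. So $\nu_{L,\phi}$ has a weak limit $\nu_\phi$. By polynomial approximation, $\psi_L$ converges uniformly on compact subsets of $(0,\infty)\times\R$ to
\[
\psi(M,\phi)=\frac12\int\log(M^2+t^2)\,(\nu_0-\nu_\phi)(dt).
\]
This function is continuous, non-negative and real-analytic in $M>0$.

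The second moment of $\nu_\phi$ does not depend on $\phi$. In $\tr(H^{(2)})^4$, the eight walks around a plaquette of flux $\pm\phi$ contribute $-\frac12\cos\phi$ in total. One plaquette in four has this flux, and the others have none. Therefore
\begin{equation}\label{e.largeM}
\psi(M,\phi)=\frac{1-\cos\phi}{32M^4}+O(M^{-6})\qquad(M\to\infty),
\end{equation}
uniformly in $\phi$. In particular, if $\cos\phi\neq1$, the zeros of $\psi(\cdot,\phi)$ are isolated.

\emph{Step 4: conclusion.}
In \eqref{e.reduce}, keep only the momenta in $\Omega=\{\cos^2k_3+\cos^2k_4\geq1\}\subset[0,2\pi]^2$. For fixed $m$, uniformly in $\phi$,
\[
\Psi_L(m,\phi)\geq\Psi(m,\phi)-o(1),\qquad\Psi(m,\phi):=\int_\Omega\psi(M,\phi)\,\frac{dk_3\,dk_4}{(2\pi)^2}.
\]
The function $\Psi$ is continuous on $[0,\infty)\times\R$. Since $M$ ranges over an interval, Step 3 shows that $\Psi>0$ whenever $\cos\phi\neq1$. Under \eqref{e.badangle} we get $\Psi\geq c(1+m)^{-4}$, by \eqref{e.largeM} for large $m$ and by compactness otherwise.
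\end{proof}

\subsection{A lower bound on the partition function.}
To make use of Proposition \ref{p.flux}, we can afford to lose only a small fraction of its gain per flavour. The difficulty is that $\log\D_m$ is singular when $m=0$.

\begin{proposition}\label{p.Z}
If $\lambda\geq2$, then $Z_L\geq(C\lambda)^{-CV}e^{6n\beta V}\prod_j\D_{m_j}(\1)$.
\end{proposition}

\begin{proof}
Put $\delta=\lambda^{-2}$ and $\rho=1-\delta$. Orient each edge from its even to its odd endpoint. Let $W_e$ be independent Haar matrices, and set
\[
U_\zeta(e):=(\rho+\zeta W_e)(1+\rho\zeta W_e)^{-1}.
\]
This is holomorphic in $\zeta$ near the closed unit disc, and equals $\rho$ at $\zeta=0$. For $|\zeta|=1$ it is a unitary gauge field whose law does not depend on $\zeta$. We write $\mathbf E$ for expectation under this law.

The density of each $U(e)$ is the Poisson kernel $(1-\rho^2)^{n^2}|\det(1-\rho U(e))|^{-2n}$ \cite{Hua}, which is at most $(2/\delta)^{n^2}$. By Jensen's inequality,
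\[
\log Z_L\geq-4n^2V\log(2/\delta)+\beta\sum_p\mathbf E\Re\tr U_p+\sum_j\mathbf E\log\D_{m_j}(U).
\]
Averaging over $\zeta$ shows that $\mathbf EU(e)=\rho$. Hence $\mathbf E\tr U_p=n\rho^4\geq n(1-4\delta)$ and $\mathbf E|U(e)-1|^2=2n\delta$.

Suppose first that $m\leq20$. The matrix $K$ in \eqref{e.bip} is linear in the matrices $U(e)$ with our orientation, so $K_\zeta:=K(U_\zeta)$ is holomorphic. By Cauchy--Binet, $\det(m^2+K_\zeta K_\zeta^*)$ is a sum of squared moduli of holomorphic functions. Its logarithm is therefore subharmonic, and
\[
\mathbf E\log\D_m(U)\geq\log\det\big(m^2+\rho^2K(\1)K(\1)^*\big)\geq\log\D_m(\1)+nV\log\rho .
\]
If $m>20$, we use Lemma \ref{l.hop} and the bound $\mathbf E|\tr(1-U_\gamma)|\leq C|\gamma|\sqrt\delta$. In both cases,
\[
\mathbf E\log\D_m(U)\geq\log\D_m(\1)-C\sqrt\delta\,(1+m)^{-4}V .
\]
The total loss from the plaquettes and the determinants is at most $C\sqrt\delta\,\lambda V=CV$.
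\end{proof}

\begin{proof}[Proof of Proposition \ref{p.peierls}]
A bad plaquette has $\Re\tr U_p\leq n-c$. So Propositions \ref{p.flux} and \ref{p.Z} give
\[
\P_L(\text{all of $\calC$ is bad})\leq(C\lambda)^{CV}e^{-c\lambda V}\leq e^{-c\lambda V/2}
\]
once $\lambda_+$ is large. One of the $24$ images of $\calC$ contains at least $|S|/24$ plaquettes of $S$. Apply \eqref{e.chess} to it.
\end{proof}

\section{Removing the monopoles}\label{s.monopoles}

From now on $\lambda\geq\lambda_+$ and $\P$ is a state. Limits in $L$ are taken along the sequence defining $\P$.

\subsection{A random lift.}
Fix a smooth even function $\chi\geq0$, supported in $[-3\pi/2,3\pi/2]$, with $\sum_{k\in\Z}\chi(t+2\pi k)^2=1$ for all $t$. Given $U$, choose independently for each plaquette a real number
\[
F(p)\in\d\theta(p)+2\pi\Z,\qquad\text{with probability }\chi(F(p))^2 .
\]
We keep the notation $\P_L,\P$ for the joint laws of $(U,F)$, which still converge weakly. If $|[\d\theta(p)]|\leq\pi/2$, then $F(p)=[\d\theta(p)]$.

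The \emph{monopole current} is the $3$-form $q:=\d F/2\pi$. It is closed and integer-valued, and $|q|\leq4$. A cube with $q\neq0$ has a bad face.

Join two $4$-cells if $q$ is non-zero on their common cube. The components of this graph, other than isolated points, will be called \emph{clusters}. Let $\Gamma_v$ be the cluster of the $4$-cell $v$, or the empty set if $v$ is isolated.

\begin{lemma}\label{l.tail}
If $\lambda_+$ is large enough, then $\P(|\Gamma_v|\geq k)\leq e^{-c\lambda k}$ for all $k\geq1$.
\end{lemma}

\begin{proof}
On this event there is a connected set of $k$ four-cells, containing $v$, each of which has a bad plaquette. A plaquette lies in four $4$-cells. So at least $k/4$ of the at most $24k$ plaquettes involved are bad. There are at most $C^k$ choices for the cells and the plaquettes, and Proposition \ref{p.peierls} gives the bound under $\P_L$. The event depends on finitely many values of the integer-valued field $q$, so the bound passes to the limit.
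\end{proof}

\subsection{The closed field.}
For a finite cluster $\Gamma$, let $q_\Gamma$ be the restriction of $q$ to the cubes of $\Gamma$. It is closed, and $\|q_\Gamma\|_{\ell^1}\leq16|\Gamma|$. Let $\square_\Gamma$ be the smallest closed axis-parallel box containing the centres of the cells of $\Gamma$.

\begin{lemma}\label{l.sheet}
There is a $2$-form $M$, supported on plaquettes with centre in $\square_\Gamma$, such that $\d M=q_\Gamma$ and $\|M\|\leq256|\Gamma|^2$.
\end{lemma}

\begin{proof}
On the dual lattice, $q_\Gamma$ is a divergence-free integer flow. It is therefore a sum of closed paths in $\square_\Gamma$, of total length $\|q_\Gamma\|_{\ell^1}$. Sort the steps of a closed path of length $\ell$ according to their axis, by at most $\ell^2$ exchanges of consecutive steps. Each exchange moves the path across one dual plaquette inside $\square_\Gamma$, and the sorted path is zero as a flow. Adding up these dual plaquettes gives $M$, with $\|M\|_{\ell^1}\leq\|q_\Gamma\|_{\ell^1}^2$.
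\end{proof}

Let $M_\Gamma$ be the real $2$-form of least $\ell^2$ norm among those of Lemma \ref{l.sheet}. It is unique, and hence covariant under all lattice symmetries. Define
\begin{equation}\label{e.B}
\tF:=F-2\pi\sum_\Gamma M_\Gamma,\qquad B:=\E[\tF\mid U].
\end{equation}
Define $\tF^{(r)}$ and $B^{(r)}$ in the same way, keeping only the clusters with $|\Gamma|\leq r$. Then $\tF^{(r)}(p)$ is a bounded function of the values of $F$ within $\ell^\infty$-distance $r$ of $p$. So $B^{(r)}(p)$ is a bounded function of the plaquette angles in the same region.

\begin{proposition}\label{p.B}
The field $B$ is well defined, centred and covariant under lattice symmetries. It satisfies (a) and (b) of Theorem \ref{t.photon}. Moreover, for every finitely supported $2$-form $h$,
\begin{equation}\label{e.noise}
\E\big[\langle\tF,h\rangle^2\big]\leq\E\big[\langle B,h\rangle^2\big]+C\|\d^*h\|^2 .
\end{equation}
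\end{proposition}

\begin{proof}
By Lemma \ref{l.sheet},
\[
\sum_{|\Gamma|=k}|M_\Gamma(p)|\leq256k^2\sum_{|v-p|_\infty\leq k}\1_{\{|\Gamma_v|=k\}}.
\]
By Lemma \ref{l.tail}, almost surely all clusters are finite and the sum in \eqref{e.B} is locally finite. Also, for $r\geq0$,
\begin{equation}\label{e.approx}
\|\tF(p)-\tF^{(r)}(p)\|_{L^2}\leq C\sum_{k>r}k^6e^{-c\lambda k/2}\leq Ce^{-c\lambda(r+1)/4}.
\end{equation}
We have $\d\tF=2\pi q-2\pi\sum_\Gamma q_\Gamma=0$, and so $\d B=0$. Since conditional expectation contracts $L^2$, the bound \eqref{e.approx} gives the second claim in (b). The first claim follows from the case $r=0$ and the bound $\P(|[\d\theta(p)]|>\pi/2)\leq e^{-c\lambda}$. The field is centred because some lattice symmetry reverses the orientation of any given plaquette.

Put $Y=\tF-B$, so that $\E\langle\tF,h\rangle^2=\E\langle B,h\rangle^2+\E\langle Y,h\rangle^2$. Given $U$, the variables $\tF^{(r)}-B^{(r)}$ at two plaquettes at distance more than $2r$ are independent and centred. By \eqref{e.approx}, the kernel $\E[Y(p)Y(p')]$ is thus bounded by $Ce^{-c|p-p'|}$. As $\d Y=0$, Lemma \ref{l.kernel}(b) gives \eqref{e.noise}.
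\end{proof}

\section{The photon pole}\label{s.pole}

For a finitely supported real $1$-form $f$, consider the flow
\begin{equation}\label{e.flow}
U(e)\mapsto e^{itf(e)/n}U(e),\qquad F\mapsto F+t\,\d f .
\end{equation}
It shifts $\theta$ by $tf$ and leaves $q$ unchanged. Write $\partial_f$ for the derivative at $t=0$, and $\partial_e$ when $f$ is the indicator of an edge.

\subsection{Vacuum polarization.}
Let $G_j$ be the propagator of flavour $j$. Passing to a subsequence, we may assume that the limits
\[
g_j(x):=\lim_L\E_L|G_j(0,x)|^2\in[0,\infty]
\]
exist. Define
\[
\Pi:=\sum_{j=1}^N\sum_{x\in\Z^4}(1+|x|^2)g_j(x).
\]

\begin{lemma}\label{l.Pi}
If all masses are positive, then $\Pi\leq C\sum_j(m_j^{-2}+m_j^{-4})$.
\end{lemma}

\begin{proof}
Since $\|G\|\leq1/m$, we have $\sum_x|G(x,0)|^2\leq n/m^2$. Let $\varphi$ be multiplication by the Euclidean distance to $0$ on the torus. Then $\|[\varphi,H]\|\leq4$ and $[\varphi,G]=-iG[\varphi,H]G$. As $\varphi(0)=0$,
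\[
\sum_x\varphi(x)^2|G(x,0)|^2=\sum_x\big|[\varphi,G](x,0)\big|^2\leq16n/m^4 .
\]
Both bounds hold for every gauge field. Conclude by Fatou's lemma.
\end{proof}

\begin{lemma}\label{l.polar}
If $\Pi<\infty$, then along a further subsequence, for all finitely supported $f$,
\[
\lim_L\ -\sum_j\E_L\big[\partial_f^2\log\D_{m_j}\big]\leq C\,\Pi\,\|\d f\|^2 .
\]
\end{lemma}

\begin{proof}
Let $\K_L(e,e')=-\sum_j\E_L[\partial_e\partial_{e'}\log\D_{m_j}]$. We have
\begin{equation}\label{e.hess}
\partial_e\partial_{e'}\log\D_m=i\tr(G\,\partial_e\partial_{e'}H)+\tr(G\,\partial_eH\,G\,\partial_{e'}H),
\end{equation}
and the first term vanishes unless $e=e'$. The operator $\partial_eH$ has two non-zero blocks, each of norm at most $1/2$. So each $\K_L(e,e')$ is bounded in $L$, and we may assume that $\K_L\to\K$ pointwise. For $e\neq e'$,
\[
|\K(e,e')|\leq C\sum_j\sum_{x\in e,\ y\in e'}g_j(y-x).
\]
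Hence the second moment of $\K$ is at most $C\Pi$. The kernel $\K$ inherits the lattice symmetries, and $\K\d=0$ because $\D_m$ is gauge invariant. Apply Lemma \ref{l.kernel}(a).
\end{proof}

\subsection{The Cram\'er--Rao inequality.}

\begin{proposition}\label{p.pole}
If $\Pi<\infty$, then \eqref{e.pole} holds with $\kappa=\beta+C(1+\Pi)$.
\end{proposition}

\begin{proof}
Fix finitely supported $f$ and $h$ and an integer $r$. Take $L$ large, and suppose for now that all masses are positive. The pair $(U,F)$ has density
\[
\mathsf p(U,F)=\mathsf p_0(U)\prod_p\chi(F(p))^2
\]
with respect to Haar measure times counting measure on the lifts, where $\mathsf p_0$ is the density in \eqref{e.model}. The flow \eqref{e.flow} preserves this reference measure.

Let $O=\langle\tF^{(r)},h\rangle$, viewed as a local function on the torus. It differs from $\langle F,h\rangle$ by a function of $q$, so $\partial_fO=\langle\d f,h\rangle$. Integration by parts gives
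\[
\langle\d f,h\rangle=-\E_L[O\,\partial_f\log\mathsf p],\qquad\text{hence}\qquad\langle\d f,h\rangle^2\leq\E_L[O^2]\;\E_L\big[(\partial_f\log\mathsf p)^2\big].
\]
Now
\[
\partial_f\log\mathsf p=\partial_f\log\mathsf p_0+2\sum_p\frac{\chi'}\chi(F(p))\,\d f(p).
\]
Given $U$, the variables $(\chi'/\chi)(F(p))$ are independent. Their means are $\sum_k(\chi\chi')(t+2\pi k)=0$ and their variances are $\sum_k\chi'(t+2\pi k)^2\leq C$, where $t=[\d\theta(p)]$. A second integration by parts gives $\E_L[(\partial_f\log\mathsf p_0)^2]=-\E_L[\partial_f^2\log\mathsf p_0]$. Finally, $-\partial_f^2\Re\tr U_p\leq\d f(p)^2$. Altogether,
\begin{equation}\label{e.CR}
\langle\d f,h\rangle^2\leq\E_L[O^2]\Big((\beta+C)\|\d f\|^2-\sum_j\E_L\big[\partial_f^2\log\D_{m_j}\big]\Big).
\end{equation}

This inequality extends to vanishing masses. Indeed, by \eqref{e.bip}, at fixed $L$ the product $\D_m\|G\|^2$ is bounded uniformly in $U$ and $m\leq1$. By \eqref{e.hess}, dominated convergence therefore applies as $m_j\downarrow0$.

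Let $L\to\infty$ in \eqref{e.CR} using Lemma \ref{l.polar}, and then $r\to\infty$ using \eqref{e.approx}. We obtain
\[
\langle\d f,h\rangle^2\leq\kappa\,\|\d f\|^2\,\E\big[\langle\tF,h\rangle^2\big].
\]
Optimize over $f$ with \eqref{e.sup}, and apply \eqref{e.noise}.
\end{proof}

\section{Proof of the main theorems}\label{s.proof}

\subsection{Slow decay of correlations.}

\begin{lemma}\label{l.slow}
Let $X$ be a stationary square-integrable $2$-form with $\d X=0$, whose two-point function is invariant under permutations of the coordinates. If $X$ satisfies \eqref{e.pole} for some $\kappa<\infty$, then it satisfies \eqref{e.slow}. In particular $\sum_x|\E[X_{12}(0)X_{12}(x)]|=\infty$.
\end{lemma}

\begin{proof}
Let $S$ be the sum in \eqref{e.slow}, and put $a=\sum_{|x|_\infty\leq R}\E[X_{12}(0)X_{12}(x)]$. Both are unchanged if $12$ is replaced by another pair $\mu\nu$.

Let $u$ be a function supported in a cube of side $R$, and write $X_{\mu\nu}(u)=\sum_xu(x)X_{\mu\nu}(x)$. We have
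\[
\sum_yu(y)u(y+x)=\|u\|^2-\tfrac12\|u-u(\cdot+x)\|^2,\qquad\|u-u(\cdot+x)\|\leq|x|\,\|\nabla u\| .
\]
Therefore
\begin{equation}\label{e.white}
\Big|\E\big[X_{\mu\nu}(u)^2\big]-a\|u\|^2\Big|\leq\tfrac12S\,\|\nabla u\|^2 .
\end{equation}

Fix $w\in C_c^\infty((0,\frac12)^4)$ with $\int(\partial_3w)^2>2\int(\partial_1w)^2+2\int(\partial_2w)^2$, and put $u(x)=w(x/R)$. As $R\to\infty$, $R^{-2}\|\nabla_\mu u\|^2\to\int(\partial_\mu w)^2$, while the second differences of $u$ stay bounded in $\ell^2$. Since $\d X=0$,
\[
X_{12}(\nabla_3^*u)=X_{13}(\nabla_2^*u)-X_{23}(\nabla_1^*u).
\]
Taking second moments and using \eqref{e.white}, we find
\[
a\big(\|\nabla_3u\|^2-2\|\nabla_1u\|^2-2\|\nabla_2u\|^2\big)\leq CS .
\]
So $a\leq CS/R^2$ for large $R$.

Now let $f$ be the $1$-form with first component $u$ and other components zero, and take $h=\d f$. By \eqref{e.white} and the bound on $a$, we have $\E\langle X,h\rangle^2\leq CS$. On the other hand, \eqref{e.pole} and \eqref{e.sup} give
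\[
\E\langle X,h\rangle^2\geq\kappa^{-1}\|h\|^2-C\|\d^*h\|^2\geq cR^2/\kappa-C .
\]
This proves \eqref{e.slow}. If the correlations were summable, dominated convergence would give $S=o(R^2)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t.photon}]
Parts (a) and (b) are in Proposition \ref{p.B}. Part (c) follows from Proposition \ref{p.pole} and Lemma \ref{l.Pi}, and part (d) from Lemma \ref{l.slow}.
\end{proof}

\subsection{Absence of a mass gap.}
We do not know that $\P$ is ergodic, so slow decay could in principle come from a mixture of phases. We first project out that possibility.

\begin{proof}[Proof of Theorem \ref{t.main}(ii)]
Let $\mathsf E_\mu$ be the orthogonal projection in $L^2(\P)$ onto the functions invariant under translation by $2e_\mu$. These projections commute with each other and with all translations. Put
\[
B^\circ:=\prod_{\mu=1}^4(1-\mathsf E_\mu)B .
\]
This field is stationary and closed, and its two-point function is invariant under permutations.

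It also satisfies \eqref{e.pole}. To see this, let $\mathsf A_{\mu,\ell}$ be the average of the translations by $2ke_\mu$ for $1\leq k\leq\ell$, and apply \eqref{e.pole} to $h_\ell=\prod_\mu(1-\mathsf A_{\mu,\ell})h$. As $\ell\to\infty$ we have $h_\ell\to h$ in $\ell^2$, so the right-hand side converges to that for $h$. By the mean ergodic theorem, $\langle B,h_\ell\rangle\to\langle B^\circ,h\rangle$ in $L^2(\P)$. By Lemma \ref{l.slow}, the correlations of $B^\circ$ are not summable.

Suppose now that $\mathsf T$ has no spectrum in $(1-\varepsilon,1)$. Let $O,O'$ be real bounded local gauge-invariant functions, supported in $\{x_1\leq0\}$ and $\{x_1\geq1\}$ respectively. Let $O'_k$ be the translate of $O'$ by $2ke_1$. Then $\E[OO'_k]=\langle\vartheta O,\mathsf T^kO'\rangle_{\mathcal H}$. This converges as $k\to\infty$, and by the mean ergodic theorem the limit is $\E[O\,\mathsf E_1O']$. The spectral theorem gives
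\[
\big|\E[O\,(1-\mathsf E_1)O'_k]\big|\leq(1-\varepsilon)^k\|O\|_{L^2}\|O'\|_{L^2}.
\]
By symmetry, the same holds for every hyperplane that bisects edges.

Take two plaquettes $p,p'$ whose $\mu$th coordinates differ by $t$. Apply the last bound to $B^{(r)}(p)$ and $B^{(r)}(p')$ with $r=\lfloor t/4\rfloor$, and use Theorem \ref{t.photon}(b). For some $\alpha>0$ and $C'<\infty$,
\[
\big|\E[B(p)\,(1-\mathsf E_\mu)B(p')]\big|\leq C'e^{-\alpha t},
\]
uniformly in the other coordinates. For $\nu\neq\mu$, $\mathsf E_\nu$ is a strong limit of averages of translations that do not change $t$. Inserting the three factors $1-\mathsf E_\nu$ therefore multiplies the bound by at most $8$. Choosing $\mu$ to maximize $t$, we obtain
\[
\big|\E[B^\circ(p)B^\circ(p')]\big|\leq8C'e^{-\alpha|p-p'|_\infty}.
\]
This is summable, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t.main}(i)]
If $\lambda\leq21^{-4}$, all masses are at least $20$. By Lemma \ref{l.hop}, every state is then a Gibbs measure for an interaction $(\Phi_\gamma)$, indexed by closed walks, with
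\[
\sum_{\gamma\ni e}e^{|\gamma|}\|\Phi_\gamma\|_\infty\leq C\lambda .
\]
The walks that wind around the torus contribute nothing in the limit. When the left-hand side is below an absolute constant, Dobrushin's theorem \cite{Ku,Ge} states that the Gibbs measure is unique and that covariances of bounded local functions decay exponentially, at a rate independent of the functions. Such functions are dense in $\mathcal H$, so the spectral theorem gives a gap.
\end{proof}

\section{Corollaries}\label{s.coro}

\subsection{A photon in a purely fermionic model.}

\begin{proof}[Proof of Corollary \ref{c.fermi}]
Write each determinant in \eqref{e.model} as a Grassmann integral. At $\beta=0$, the angle of an edge $e=(x,y)$ appears only in the factor
\[
\exp\Big(-\tfrac i2\eta_e\big(e^{i\theta(e)}\bar\psi_x\cdot\psi_y+e^{-i\theta(e)}\bar\psi_y\cdot\psi_x\big)\Big).
\]
Its average over $\theta(e)$ is the edge weight in \eqref{e.fermi}. This weight is even and has constant term $1$, so it is invertible.

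Let $O$ be a continuous gauge-invariant function of the edges of a box. Integrate $O$ against the factors of these edges, and divide by their averages. This gives a local polynomial $\widehat O$ in $\psi,\bar\psi$. By gauge invariance it does not depend on the choice of signs, so the construction commutes with translations. For functions on disjoint boxes, the expectations of $\widehat O$ and $\widehat O\widehat O'$ under \eqref{e.fermi} are $\E_L[O]$ and $\E_L[OO']$.

Pass to a subsequence along which $\P_L$ converges. If all truncated correlations of local polynomials decayed at some rate $\mu>0$, so would all covariances of such functions $O$. The state would then have a mass gap, contrary to Theorem \ref{t.main}(ii).
\end{proof}

\subsection{Massless flavours.}
Theorem \ref{t.main}(ii) is uniform in the masses, but $\kappa$ is not. When some masses vanish, we still get long-range correlations.

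\begin{corollary}\label{c.chiral}
Let $\lambda\geq\lambda_+$ and $m_1,\dots,m_N\geq0$. In every state, at least one of the following holds.
\begin{enumerate}[(i)]
\item There is no mass gap, and the conclusions of Theorem \ref{t.photon} hold for some $\kappa<\infty$.
\item For some flavour $j$ with $m_j=0$, along a subsequence of the volumes defining the state,
\[
\sum_x|x|^2\lim_L\big|\langle\bar\psi_j\psi_j(0)\,\bar\psi_j\psi_j(x)\rangle_L\big|=\infty .
\]
\end{enumerate}
\end{corollary}

\begin{proof}
The proofs of Theorems \ref{t.photon} and \ref{t.main}(ii) used the positivity of the masses only to ensure that $\Pi<\infty$. So if $\Pi<\infty$ we are in case (i).

Otherwise, by the proof of Lemma \ref{l.Pi}, $\sum_x(1+|x|^2)g_j(x)=\infty$ for a massless flavour $j$. For this flavour $G_j(x,x)=0$, by \eqref{e.bip}. Wick's rule then gives $\langle\bar\psi_j\psi_j\rangle_L=0$ and
\[
\langle\bar\psi_j\psi_j(0)\,\bar\psi_j\psi_j(x)\rangle_L=-\E_L\tr\big[G_j(0,x)G_j(x,0)\big]=\mp\E_L|G_j(0,x)|^2 .\qedhere
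\]
\end{proof}

\section{Concluding remarks}

\begin{remark}
For $n=1$, all results hold for the Villain weight $v(t)=\sum_ke^{-\beta(t+2\pi k)^2/2}$ considered in \cite{GS}, with the convention $v\equiv1$ at $\beta=0$. Indeed, we used only the following properties of the plaquette weight. It is even and positive definite. It satisfies $(\log v)''\geq-\beta$. It is at most $Ce^{-c\beta}v(0)$ on bad plaquettes. For small $\beta$, the oscillation of its logarithm is $O(\beta)$.
\end{remark}

\begin{remark}
For the trivial gauge field and equal small masses, $\Pi$ is of order $N\log(1/m)$. So the constant $\beta+C(1+\Pi)$ of Proposition \ref{p.pole} has the form of Landau's formula for the inverse renormalized charge. Under the interacting measure we only have the cruder bound of Lemma \ref{l.Pi}.
\end{remark}

\begin{remark}
Our bounds on the photon are one-sided. We expect $B$ to converge at large scales to a free Maxwell field, and the plaquette angle itself to have correlations of order $|x|^{-4}$, but we prove neither. Nor do we prove that chiral symmetry is restored at $\beta=0$ for many massless flavours, as the simulations of \cite{FKU} suggest in the non-abelian case.
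\end{remark}

\end{document}
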